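\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs,enumerate}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}{Setting}[section]
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbf{Z}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\As}{\mathscr{A}}
\newcommand{\Cs}{\mathscr{C}}
\newcommand{\Ds}{\mathscr{D}}
\newcommand{\Es}{\mathscr{E}}
\newcommand{\Fs}{\mathscr{F}}
\newcommand{\Gs}{\mathscr{G}}
\newcommand{\Hs}{\mathscr{H}}
\newcommand{\Ks}{\mathscr{K}}
\newcommand{\Ls}{\mathscr{L}}
\newcommand{\Ms}{\mathscr{M}}
\newcommand{\Ns}{\mathscr{N}}
\newcommand{\Os}{\mathscr{O}}
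\newcommand{\Ps}{\mathscr{P}}
\newcommand{\Ts}{\mathscr{T}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Xk}{\mathfrak{X}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\val}{\mathrm{val}}

\begin{document}

\title[Radii of convergence \textit{via} pluricanonical forms]{A characterisation of the radii of convergence of $p$-adic differential equations \textit{via} pluricanonical forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The radius of convergence of a differential equation on a Berkovich curve is known to be continuous, piecewise $\log$-linear and controlled by a locally finite graph. We determine exactly which functions occur. On a compact quasi-smooth curve over an algebraically closed non-archimedean field of characteristic~0, they are the finite minima of explicit functions attached to global pluricanonical forms. Over~$\mathbf{C}_p$, it follows that the known necessary conditions are sufficient. For other residue fields, we find new constraints.
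\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a quasi-smooth Berkovich curve over a non-archimedean field~$K$ of characteristic~0, and let $\Fs$ be a vector bundle with connection on~$X$. The size of the discs on which $\Fs$ is trivial is measured by a function $\Rc_S(\cdot,\Fs)\colon X\to(0,1]$, the radius of convergence. Its normalisation depends on a weak triangulation~$S$.

Many properties of this function have been established. G.~Christol and B.~Dwork proved its continuity along the skeleton of an annulus (see~\cite{CD}), and F.~Baldassarri on a whole curve (see~\cite{Bal}). A.~Pulita and J.~Poineau showed that it is piecewise $\log$-linear and locally constant outside a locally finite graph (see~\cite{Pul,PPII}). In~\cite{PP}, they recovered this continuity and finiteness theorem by potential theory, for boundary-free curves. K.~Kedlaya showed that the graph avoids the points of type~4 (see~\cite{KedLG}). Super-harmonicity inequalities and bounds on the size of the graph may be found in~\cite{KedLG,PPIV}.

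All these results give necessary conditions on the function. Our purpose is to replace them, on compact curves, by a necessary and sufficient one. Let $s$ be a global section of~$\Omega_X^{\otimes n}$. Expand it as $\sum_k a_kh^k\,\mathrm{d}h^n$ on the unit disc around~$x$ provided by~$S$, and set
\[\Rc_S(x,s)=\min\Big(1,\ \inf_{k\ge0}|a_k|^{-1/(n+k)}\Big).\]
We prove that \emph{a function on~$X$ is the radius of convergence of a connection if, and only if, it is the minimum of finitely many functions $\Rc_S(\cdot,s)$} (theorem~\ref{thm:main}). The direct implication strengthens the continuity and finiteness theorem, which we use in its proof: the radius is governed by finitely many global analytic objects. The converse shows that, if the rank is left free, no further constraint exists.

Here is how the proof goes when the residue characteristic~$p$ is positive, which is the main case. For large~$m$, the matrix of $(\mathrm{d}/\mathrm{d}t)^{p^m}$ on~$\Fs$ behaves almost like a tensor. Its characteristic polynomials glue on the special fibre of a model of~$X$, and this produces the forms.

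In the other direction, an operator of order~$np^m$ whose constant term is a multiple of~$s^{p^m}$ has nearly the radius of~$s$. We lose control of it where the radius is required to be maximal, and the order grows as the error decreases, so that one cannot pass to the limit. We therefore build exact solutions locally, from Dwork exponentials. They do not agree on overlaps, but they do after tensoring with a suitable global connection of larger radius. This connection comes from a ramified cover of~$X$, and the approximate solutions serve to remove its singularities.

Two limitations should be mentioned. We only deal with the first radius of convergence. Moreover, for $p>0$, we do not bound the weights of the forms in terms of the rank, nor the rank in terms of the weights.

\begin{setting}
The field $K$ is complete, algebraically closed, non-trivially valued, of characteristic~0 and residue characteristic $p\ge0$. The curve $X$ is compact, connected, separated, quasi-smooth and strictly $K$-analytic, hence affinoid or projective. It is endowed with a weak triangulation~$S$. A \emph{connection} is a non-zero vector bundle with connection. A \emph{form of weight $n\ge1$} is a section of~$\Omega^{\otimes n}$. If $p>0$, we fix $\pi\in K$ with $\pi^{p-1}=-p$ and set $\omega=|\pi|$. If $p=0$, we set $\omega=1$. We write $a^+=\max(a,0)$.
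\end{setting}

\section{Definitions}

We use the structure theory of curves freely (see \cite[chapter~4]{Ber90} and~\cite{Duc}). The analytic skeleton~$\Gamma_X$ is the set of points that have no open disc as a neighbourhood. A \emph{circle} is an affinoid domain isomorphic to $\{|t|=1\}$.

\subsection{Radius of convergence}

Let $x\in X$. Choose an algebraically closed complete extension $L$ of~$K$ and a point $\tilde x\in X(L)$ over~$x$. Identify the connected component of $X_L\setminus\Gamma_{S_L}$ containing~$\tilde x$ with the open unit disc, by means of a coordinate~$h$ vanishing at~$\tilde x$.

\begin{definition}
The radius $\Rc_S(x,\Fs)$ of a connection~$\Fs$ is the largest $\rho\le1$ such that $\Fs$ is trivial on $\{|h|<\rho\}$. The radius $\Rc_S(x,s)$ of a form $s=\sum a_kh^k\,\mathrm{d}h^n$ is the largest $\rho\le1$ such that $|a_k|\rho^{n+k}\le1$ for all~$k$.
\end{definition}

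\subsection{Conductors}\label{sec:conductors}

It is convenient to work with invariants that do not involve~$S$. Let $x$ be a point of type~2 or~3. In type~3, a \emph{parameter} at~$x$ is a coordinate on an annulus whose skeleton contains~$x$. In type~2, it is a non-zero constant multiple of a function of absolute value~1 at~$x$ whose reduction is a separating function on the residue curve~$\Cs_x$. If $t$ is a parameter, then $t/t(\tilde x)-1$ identifies a neighbourhood $D_x$ of~$\tilde x$ with the open unit disc. This \emph{generic disc} is the largest open disc around~$\tilde x$ that lies over~$x$ (see \cite[section~2.2]{PPII}). Functions defined near~$x$ have constant absolute value on it, so that $|t^k\partial^kf/k!|\le|f|$ at~$x$, where $\partial=\mathrm{d}/\mathrm{d}t$.

\begin{definition}
The \emph{conductor} $c_\Fs(x)\ge0$ of a connection~$\Fs$ is defined by the condition that $\ee^{-c_\Fs(x)}$ is the radius of the largest open disc of~$D_x$, centred at~$\tilde x$, on which $\Fs$ is trivial. For a form $s=g\,(\mathrm{d}t/t)^n$, we set
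\[\|s\|_x=|g(x)|\quad\text{and}\quad \ell_s(x)=\tfrac1n\log\|s\|_x.\]
We say that $\Fs$ is \emph{$s$-bounded} if $c_\Fs\le\ell_s^+$.
\end{definition}

The norm $\|\cdot\|$ is M.~Temkin's K\"ahler norm (see~\cite{Tem}). For functions or forms, $f\approx g$ means $\|f-g\|<\|g\|$. We will use the following standard facts (see \cite[chapters~6, 9 and~11]{KedBook} and~\cite{PPII}).
\begin{enumerate}[(C1)]
\item If $|t(x)|=1$, the spectral radius of~$\partial$ on $\Fs\otimes\Hs(x)$ is $\omega\ee^{c_\Fs(x)}$.
\item We have $c_{\Fs\oplus\Gs}=\max(c_\Fs,c_\Gs)\ge c_{\Fs\otimes\Gs}$, with equality wherever $c_\Fs\ne c_\Gs$.
\item The functions $c_\Fs$ and $\ell_s$ are continuous along segments, and convex along skeletons of annuli.
\item (Transfer.) Let $D$ be an open disc with boundary~$x$. Then $\Fs$ is trivial on~$D$ if, and only if, $c_\Fs(x)=0$. If $x'\in D$ lies at distance~$a$ from~$x$, then $c_\Fs(x')\le(c_\Fs(x)-a)^+$ and $\ell_s(x')\le\ell_s(x)-a$. The last inequality is an equality if $s$ has no zero in~$D$.
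\end{enumerate}

Let $A(x)$ be the distance from $x$ to~$\Gamma_S$. We have $c_\Fs=(-\log\Rc_S(\cdot,\Fs)-A)^+$. Likewise, $-\log\Rc_S(\cdot,s)=A+\ell_s^+$ on~$\Gamma_S$ and wherever $\ell_s\ge0$. The function $\Rc_S(\cdot,s)$ is constant on the closure of any open disc of $X\setminus\Gamma_S$ on which $s$ does not vanish, or on which $\ell_s<0$. Hence it is continuous and factorises through a finite graph, with $\log$-slopes in~$\frac1n\Z$.

\begin{lemma}\label{lem:dictionary}
If $c_\Fs=\max_j\ell_{s_j}^+$ for finitely many forms~$s_j$, then $\Rc_S(\cdot,\Fs)=\min_j\Rc_S(\cdot,s_j)$.
\end{lemma}
\begin{proof}
Let $a\in X(K)$. By (C4), $\Rc_S(a,\Fs)$ is the largest $\rho\le 1$ such that $c_\Fs$ vanishes at the boundary of the disc of centre~$a$ and radius~$\rho$. The same relation holds between $\Rc_S(a,s)$ and~$\ell_s^+$. Thus the two functions agree on the dense subset~$X(K)$, and both are continuous.
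\end{proof}

\subsection{Covers}

A \emph{cover} is a finite surjective morphism $\psi\colon Y\to U$ of quasi-smooth curves, possibly ramified. We set $c_\psi=c_{\psi_*\Os_Y}$, so that $\ee^{-c_\psi(x)}$ is the radius up to which $\psi$ splits in~$D_x$. We call $\psi$ $s$-bounded if $c_\psi\le\ell_s^+$. A cover and its Galois closure have the same conductor. Finite extensions $E$ of~$\Hs(x)$ correspond to covers of the germ at~$x$ (see \cite[theorem~3.4.1]{Ber93}), hence have a conductor~$c_E$.

We still write $s$ for the pull-back of a form~$s$. For $y$ over~$x$, the number $\delta(y)=\ell_s(x)-\ell_s(y)$ does not depend on~$s\neq0$. It is the logarithmic different of~\cite{CTT}. The next lemma is an elementary case of the formulas of~\cite{BP}.

\begin{lemma}\label{lem:covers}
We have $0\le\delta(y)\le c_\psi(x)$ and $c_{\psi^*\Fs}(y)\le c_\Fs(x)$. Let $a\ge c_\psi(x)$.
\begin{enumerate}[\it i)]
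\item If $c_\Fs(x)\le a$, then $c_{\psi^*\Fs}(y)\le a-\delta(y)$.
\item We have $c_{\psi_*\Gs}(x)\le a$ if, and only if, $c_\Gs(y)\le a-\delta(y)$ for all $y$ over~$x$.
\end{enumerate}
In particular, a composite of $s$-bounded covers is $s$-bounded.
\end{lemma}
\begin{proof}
The map $\psi$ sends $D_y$ to~$D_x$, and its derivative has absolute value~$\ee^{-\delta(y)}$. By the Schwarz lemma, it does not increase radii. Over the disc of radius~$\ee^{-a}$ it splits, and the sheet through a point~$\tilde y$ is the disc of radius $\ee^{\delta(y)-a}$ in~$D_y$. All the claims follow.
\end{proof}

\subsection{Skeletons and line bundles}\label{sec:models}

By a \emph{skeleton}~$\Gamma$ of~$X$, we mean that of a strictly semistable model~$\Xk$. We subdivide it whenever needed. For a piecewise linear function $\varphi$ on~$\Gamma$ and a point $x\in\Gamma\setminus\partial X$, set
\[d_\varphi(x)=2g(x)-2+\val_\Gamma(x)+\sum_{\vec v\in T_x\Gamma}\mathrm{d}_{\vec v}\varphi(x).\]
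If $X$ is projective, these numbers add up to $2g(X)-2$. If $s$ is a meromorphic form of weight~$n$, computing the degree of its reduction on~$\Cs_x$ gives
\begin{equation}\label{eq:zeros}
n\,d_{\ell_s}(x)=\text{the degree of the part of }\mathrm{div}(s)\text{ that retracts to }x.
\end{equation}

We call $\varphi$ \emph{rational} if it is linear with rational slope on each edge and takes values in $\log|K^*|$ at the vertices. Suppose that $n\varphi$ has integral slopes. The forms of weight~$n$ such that $\ell_s\le\varphi$ on~$\Gamma$ are then the sections of a line bundle $\Ls_{n,\varphi}$ on~$\Xk$. At a node, it is generated by a form $bt^j(\mathrm{d}t/t)^n$. Its degree on~$\Cs_x$ is $n\,d_\varphi(x)$. The dualising sheaf is $\Ks=\Ls_{1,0}$.

If $X$ is affinoid, we make it projective by adding finitely many open discs (see~\cite{vdP}), and $\Xk$ denotes the projective model with skeleton~$\Gamma$. We then twist $\Ls_{n,\varphi}$ by a divisor supported in the added discs, so as to give it large degree on~$\Cs_x$ for all $x\in\partial X$. Its sections still restrict to forms on~$X$.

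The Frobenius argument below is in the spirit of S.~Keel and J.~Witaszek (see~\cite{Keel,Wit}).

\begin{lemma}\label{lem:nef}
Let $\Ls$ be a line bundle on~$\Xk$ of positive total degree, with non-negative degree on every component of the special fibre. Let $Z$ be the union of the components on which its degree is~0.
\begin{enumerate}[\it i)]
\item Let $\Ns$ be a line bundle of large degree on every component. There is a non-zero map $\tau\colon\Ns\to\Ls^{k_0}$ for some~$k_0$. For all $k\ge0$, we have $H^1(\Xk,\Ns\otimes\Ls^k)=0$, and the sections of $\Ns\otimes\Ls^k$ on the special fibre lift to~$\Xk$.
\item If $p>0$ and $\Ls_{|Z}$ is torsion, some power of~$\Ls$ is generated by two global sections.
\end{enumerate}
\end{lemma}
\begin{proof}
For \textit{i)}, the map $\tau$ exists on the generic fibre, where $\Ls$ is ample, and we scale it. The group $H^1$ vanishes on the special fibre by duality, and we conclude by base change.

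For \textit{ii)}, the bundle $\Ls$ is ample on the components outside~$Z$. On the special fibre, some power of it therefore has a section that is invertible on~$Z$ and has finitely many zeros, and a second section that is invertible at these zeros. It remains to show that any section on the special fibre has a power that lifts.

Let $T$ be the zero scheme of~$\tau$. By \textit{i)}, we have $H^1(\Xk,\Ls^k)\simeq H^1(T,\Ls^k)$ for $k\ge k_0$. The $K^\circ$-torsion of~$\Os_T$ is killed by some $a\ne0$, and the quotient is finite over~$K^\circ$. Hence $a$ kills all these groups. Now take lifts $\sigma_\alpha$ of our section on a finite affine covering. The cocycle $\sigma_\alpha^{p^m}-\sigma_\beta^{p^m}$ is divisible by a constant~$a_m$ that tends to~0. When $|a_m|<|a|$, it is the coboundary of a cochain with zero reduction. Subtracting this cochain gives the lift.
\end{proof}

\section{The result}

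\subsection{Statement}

\begin{theorem}\label{thm:main}
For a map $\Rc\colon X\to(0,1]$, the following are equivalent:
\begin{enumerate}[\it i)]
\item there is a connection $\Fs$ on~$X$ such that $\Rc=\Rc_S(\cdot,\Fs)$;
\item there are finitely many forms $s_j\in H^0(X,\Omega_X^{\otimes n_j})$ such that $\Rc=\min_j\Rc_S(\cdot,s_j)$.
\end{enumerate}
If $p>0$, two forms suffice. If $p=0$ and $\Fs$ has rank~$r$, one form of each weight $1,\dots,r$ suffices.
\end{theorem}

Over fields such as~$\mathbf{C}_p$, the condition is purely combinatorial.

\begin{corollary}\label{cor:Cp}
Assume that the residue field of~$K$ is algebraic over~$\mathbf{F}_p$ and that $\Gamma_S=\Gamma_X$. A map $\Rc\colon X\to(0,1]$ is the radius of convergence of a connection if, and only if,
\begin{enumerate}[\it i)]
\item it factorises through the retraction onto a skeleton on which $\log\Rc$ is rational;
\item at each vertex $x\notin\partial X$, the sum of the slopes of $\log\Rc$ is at most $2g(x)-2+\val_{\Gamma_S}(x)$ if $x\in\Gamma_S$, and at most~0 otherwise;
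\item for each $a\in X(K)$, it is constant on the open disc of centre~$a$ and radius~$\Rc(a)$.
\end{enumerate}
\end{corollary}

\begin{remark}
For general~$K$, theorem~\ref{thm:main} says strictly more than these three conditions. Let $X$ be projective of genus~2 with good reduction, so that $\Gamma_X=\{x_0\}$. Let $x$ be a point of type~2, at distance~$b$ from~$x_0$, in the residue disc of $P\in\Cs_{x_0}$. Let $\Rc$ factorise through $[x_0,x]$, with $-\log\Rc$ decreasing linearly from $4b$ to~$2b$. The three conditions hold. If $\Rc=\min_j\Rc_S(\cdot,s_j)$, then~\eqref{eq:zeros} shows that a form attaining the minimum at~$x_0$ has all its zeros in the residue disc of~$P$. Hence $\Rc$ is not a radius of convergence unless $\Omega_{\Cs_{x_0}}(-2P)$ is torsion.
\end{remark}

The closest earlier results are the following.
\begin{enumerate}[\it i)]
\item Small radii are computed at a point by the coefficients of a cyclic operator (see~\cite{CD}). For equations of rank~1 on the line, G.~Christol and A.~Pulita gave a formula without this restriction (see~\cite{Chr} and the references in~\cite[section~4]{KedSurvey}).
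\item The inequalities in corollary~\ref{cor:Cp} are known to be necessary (see \cite[theorem~5.3.6]{KedLG}, \cite{PPIV} and~\cite{BP}).
\item L.~Xiao's refined radii attach reductions of differential forms to a connection, at a point or along an annulus (see~\cite{Xiao}). The forms of section~\ref{sec:direct} are a variant of them.
\end{enumerate}

We will use the finiteness theorem in the following form (see~\cite{PPII} and \cite[theorem~4.5.15]{KedLG}).

\begin{theorem}\label{thm:known}
The map $\Rc_S(\cdot,\Fs)$ is continuous and piecewise $\log$-linear with rational slopes. There is a smallest connected graph containing~$\Gamma_S$ outside which it is locally constant. This controlling graph is finite and contains no point of type~1 or~4.
\end{theorem}

On~$\P^1$, all connections are trivial and all forms vanish, so we exclude this curve. By lemma~\ref{lem:dictionary}, we have to show that the functions $c_\Fs$ are exactly the functions $\max_j\ell_{s_j}^+$. Unless otherwise stated, we assume that $p>0$ until section~\ref{sec:zero}.

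\subsection{Differential operators of high order}

Let $F$ be a Banach $K$-algebra with multiplicative norm. Let $t\in F$ have norm~1, and let $\partial$ be a derivation with $\partial t=1$ and $|\partial^k/k!|\le1$ for all~$k$. Fix $\lambda>\omega$, and endow the ring $F\{\partial\}$ of differential operators with the norm $|\sum a_k\partial^k|=\max|a_k|\lambda^k$. Set $\theta=|p|^m$. The constants implied by $O(\cdot)$ never depend on~$m$.

\begin{lemma}\label{lem:operators}
Let $N$ be a positive multiple of~$p^m$ and let $g\in F$ be a $p^m$-th power.
\begin{enumerate}[\it i)]
\item We have $|QQ'|=O(|Q||Q'|)$ for all operators $Q,Q'$.
\item Multiplication by $\partial^N$ or by~$g$, on either side, agrees with multiplication in the commutative polynomial ring up to a relative error $O(\theta)$.
\item If $P$ is monic of order~$N$ and acts on~$F$ with norm at most~$|N!|$, then $|P-\partial^N|=O(\theta\lambda^N)$.
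\item Let $P$ be monic of order~$N$, with $|P-\partial^N+g|=O(\theta\lambda^N)$ and $|g|\le\lambda^N$. For large~$m$, the quotient $M=F\{\partial\}/F\{\partial\}P$ is isometric to the space of operators of order less than~$N$, and $\partial^N-g$ acts on it with norm $O(\theta\lambda^N)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The sequence $|k!|\lambda^{-k}$ is bounded. For $k\ge1$, we have
\[|N(N-1)\cdots(N-k+1)|\le\theta\,|(k-1)!|\quad\text{and}\quad|\partial^kg|\le\theta\,|(k-1)!|\,|g|.\]
The Leibniz rule now gives \textit{i)} and \textit{ii)}. For \textit{iii)}, write $P=N!\sum a_k\partial^k/k!$. Evaluating on $1,t,t^2,\dots$ shows that $|a_k|\le1$, and we use the first inequality again.

For \textit{iv)}, consider the bijection $(Q,B)\mapsto QP+B$, where $B$ has order less than~$N$. By \textit{i)} and \textit{ii)}, it is within $O(\theta)$ of its commutative analogue for $\partial^N-g$, which is an isometry for the norm $\max(|Q|\lambda^N,|B|)$. So it is an isometry too. Finally, $|(\partial^N-g)B-BP|=O(\theta\lambda^N|B|)$.
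\end{proof}

\subsection{Proof of the direct implication}\label{sec:direct}

Let $\Fs$ be a connection of rank~$r$. Let $x$ be a point of type~2 with $c_\Fs(x)>0$. Choose a parameter~$t$ and a basis of~$\Fs$ near~$x$, and let $G_k$ be the matrix of~$\partial^k$. For $1\le j\le r$, let $\gamma_{j,m}$ be the $j$-th coefficient of the characteristic polynomial of $G_{p^m}\,(\mathrm{d}t/\pi)^{p^m}$. It is a form of weight~$jp^m$, unchanged by scaling~$t$.

\begin{lemma}\label{lem:charpoly}
For large~$m$, we have $\max_j\ell_{\gamma_{j,m}}(x)=c_\Fs(x)$. Given another parameter and another basis, the resulting forms satisfy $\ell_{\gamma'_{j,m}-\gamma_{j,m}}(x)<c_\Fs(x)$ for large~$m$.
\end{lemma}
\begin{proof}
Assume that $|t|=1$ and set $\lambda=\omega\ee^{c_\Fs(x)}$. We first show that $|G_k|=O(\lambda^k)$, a property that does not depend on the basis. Restrict $\Fs$ to a point of~$D_x$ of radius close to~1, and rescale. We are reduced to a differential module over the completion of~$L(t)$ for the Gauss norm, with spectral radius $\lambda>\omega$.

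If $\lambda\ge1$, the coefficient of $\partial^{r-i}$ in a monic cyclic operator is bounded by~$\lambda^i$, by the Christol--Dwork theorem (see \cite[theorem~6.5.3]{KedBook}). This gives a norm on the module for which $|\partial|\le\lambda$. If $\lambda<1$, the module has an antecedent under $v=t^p$, with spectral radius $\lambda'=\lambda^p/|p|$ (see \cite[theorem~10.4.2]{KedBook}). Its conductor is $p$ times larger, so by induction its matrices satisfy $|G'_j|=O(\lambda'^j)$. The chain rule gives $G_k=\sum_jB_{k,j}\,G'_j$, where $B_{k,j}$ is an integral combination of products $\partial^{k_1}v\cdots\partial^{k_j}v$ with $k_i\geq1$ and $\sum k_i=k$. Since $|\partial^iv|\le\lambda^i/\lambda'$ for all $i\ge1$, the bound follows.

Consequently, any operator~$Q$ acts on $\Fs\otimes\Hs(x)$ with norm $O(|Q|)$. Let $N=p^m$, and let $G$ be the $\Hs(x)$-linear map with matrix~$G_N$. By lemma~\ref{lem:operators},~\textit{ii)}, we have $|G-\partial^N|=O(\theta\lambda^N)$. Expanding the powers gives $|G^i-\partial^{Ni}|=O(\theta\lambda^{Ni})$, uniformly in~$i$, when $m$ is large. As $\partial^{Ni}$ acts with norm at least~$\lambda^{Ni}$, the spectral radius of~$G$ is~$\lambda^N$. This is the first claim.

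The estimate for $G-\partial^N$ shows that a change of basis modifies $G$ by $O(\theta\lambda^N)$. So does a change of parameter, up to the factor $(\mathrm{d}t'/\mathrm{d}t)^N$, by lemma~\ref{lem:operators},~\textit{iii)}, applied to $(\mathrm{d}t'/\mathrm{d}t)^N(\mathrm{d}/\mathrm{d}t')^N$. Since $|G|=O(\lambda^N)$, the second claim follows.
\end{proof}

\begin{proposition}\label{prop:direct}
There are forms $s_1,s_2$ on~$X$ such that $c_\Fs=\max(\ell_{s_1}^+,\ell_{s_2}^+)$.
\end{proposition}
\begin{proof}
Write $c=c_\Fs$. Take $\Gamma_S=\Gamma_X$, and let $\Gamma$ be the controlling graph. Since the radius is constant on each disc of convergence, we have $c=-\log\Rc_S(\cdot,\Fs)-A$ on~$\Gamma$. On a component of $X\setminus\Gamma$ with boundary~$x$, the value of~$c$ at distance~$a$ from~$x$ is $(c(x)-a)^+$. At an end-point of~$\Gamma$ outside~$\Gamma_X$, the slope of~$c$ is greater than~1, by transfer and the minimality of~$\Gamma$.

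By lemma~\ref{lem:charpoly}, the values of~$c$ at points of type~2 lie in $\log|K^*|$. Its slopes are rational, so its break-points, which include the above end-points, have type~2. Hence $\Gamma$ is a skeleton and $c$ is rational. Set $\Ls=\Ls_{n,c}$ for a suitable~$n$. Two sections that generate a power of~$\Ls$ will have the required property, so we check the hypotheses of lemma~\ref{lem:nef}.

Let $Z^+$ be the union of the components $\Cs_x$ with $x\notin\partial X$ and $c(x)>0$. Cover it by finitely many affine formal open subsets of the model of~$X$, each \'etale over the affine line with coordinate~$t$, or over a node $tt'=a$. We may assume that $\Fs$ is free on their generic fibres. Indeed, it is the sum of a free bundle and the line bundle of a divisor, and every point~$z$ of a given formal fibre is the divisor of $t-t(z)$ after shrinking.

The forms $\gamma_{j,m}$ are analytic on these charts. Apply lemma~\ref{lem:charpoly} at the vertices where $c>0$, and at one further point of type~2 on each edge that leaves them. For large~$m$, the maximum principle and convexity show that $\gamma_{j,m}^n$ reduces to a regular section of $\Ls^{jp^m}$ on the trace of~$Z^+$ in each chart. These sections agree at generic points, so they glue. On each component, one of them is non-zero. Thus $\Ls$ has non-negative degree on the components of~$Z^+$. On a connected union of such components of degree~0, a non-zero section vanishes nowhere, so $\Ls$ is torsion there.

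Now let $x\notin\partial X$ be a vertex with $c(x)=0$. The slopes of~$c$ at~$x$ are non-negative. The number $2g(x)-2+\val_\Gamma(x)$ is non-negative too, except at an end-point outside~$\Gamma_X$, where it is~$-1$ and the slope exceeds~1. Hence $d_c(x)\ge0$.

If $X$ is projective of genus~1, all the $d_c(x)$ must vanish. Then $\Gamma=\Gamma_X$, the function $c$ is constant on it, and an invariant form answers the question. Otherwise, $\Ls$ has positive total degree. A vertex with $c(x)=d_c(x)=0$ has genus~0 and valence~2, and $c$ vanishes on both its edges. A connected component of~$Z$ that is not contained in~$Z^+$ is therefore a chain of projective lines, on which $\Ls$ is trivial. Lemma~\ref{lem:nef} applies.
\end{proof}

\subsection{Approximate solutions}

We turn to the converse. By (C2), it is enough to realise $\ell_s^+$ for one non-zero form~$s$. Let $n$ be its weight. The first two lemmas also hold when $p=0$.

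\begin{lemma}\label{lem:projective}
It is enough to treat projective curves.
\end{lemma}
\begin{proof}
Let $X$ be affinoid, and embed it in a projective curve. Approximate $s$ by a rational form~$s'$ without poles on~$X$. Choose a non-constant rational function~$f$ with $|f|<1$ on~$X$ and a pole at every pole of~$s'$. Take $k$ large, and scale~$f$ by a unit so that $1+f^k$ has simple zeros. On the double cover $w^2=1+f^k$, the form $s'/w^n$ is regular. The curve $X$ embeds in this cover as the sheet where $w$ is close to~1. There we have $\|s'/w^n-s\|<1$, so that the two forms define the same function~$\ell^+$.
\end{proof}

From now on, until section~\ref{sec:zero}, $X$ is projective of genus $g\ge1$.

\begin{lemma}\label{lem:oper}
For every $N\ge1$, there are a line bundle~$\Ms$ and a monic differential operator $P_0\colon\Ms\to\Ms\otimes\Omega_X^{\otimes N}$ of order~$N$ such that $\|P_0f\|_x\le|N!|\,|f(x)|$ for every point~$x$ of type~2 and every section~$f$, in any trivialisation of~$\Ms$ near~$x$.
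\end{lemma}
\begin{proof}
If $g=1$, let $h$ be a coordinate that identifies the maximal open disc at the origin with the unit disc. The invariant operator that sends $f$ to $N!$ times the coefficient of~$h^N$ in $f(\cdot+h)$ is suitable, by the Cauchy inequalities.

Assume that $g\ge2$. Let $\Xk$ be the stable model and let $\Ms$ be a line bundle on it of degree $(1-N)(g-1)$. Let $\Ds_k$ be the sheaf of logarithmic differential operators $\Ms\to\Ms\otimes\Ks^N$ of order at most~$k$, with divided powers. In a logarithmic coordinate~$t$, it has the basis $(\mathrm{d}t/t)^N\,t^i\partial^i/i!$, for $i\le k$. We have $\Ds_k/\Ds_{k-1}=\Ks^{N-k}$. The sections of~$\Ds_N$ have norm at most~1 at every point of type~2. It is thus enough to lift the section~1 of $\Ds_N/\Ds_{N-1}$, and to multiply the lift by~$N!$.

Since $H^1(\Xk,\Ks^j)=0$ for $j\ge2$ (see \cite[theorem~1.2]{DM}), the obstruction lies in $H^1(\Ds_{N-1})=H^1(\Ks)=K^\circ$. This group is torsion-free, so we may work on the generic fibre. There, monic operators exist on $\Omega^{(1-N)/2}$: they are the opers of~\cite{BD}. They also exist on~$\Ms$, which differs from this bundle by a line bundle of degree~0, hence by one that admits a connection.
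\end{proof}

For $N=np^m$, let $\Ps_m(s)$ be the connection of rank~$N$ on~$X$ defined by the operator
\[P=P_0-\pi^Ns^{p^m}.\]
Locally, it is the quotient of the ring of differential operators by the left ideal generated by~$P$. Let $\nu$ be an integer prime to~$p$. We say that a connection on a circle is \emph{$\nu$-stable} if its isomorphism class is unchanged by tensoring with the connection of rank~1 whose solution is~$t^{1/\nu}$.

\begin{proposition}\label{prop:approx}
\begin{enumerate}[\it i)]
\item Let $x$ be of type~2. The conductor of $\Ps_m(s)$ at~$x$ tends to $\ell_s(x)^+$. If $\ell_s(x)>0$, it is equal to $\ell_s(x)$ for large~$m$.
\item Assume that $s\approx at^j\mathrm{d}t^n$ on a circle, with $|a|>1$. Let $\nu$ be a divisor of~$n$ that is prime to $p$ and~$j$. For large~$m$, $\Ps_m(s)$ is $\nu$-stable on this circle.
\end{enumerate}
\end{proposition}
\begin{proof}
\textit{i)} Write $\pi^Ns^{p^m}=g\,\mathrm{d}t^N$, with $|t|=1$. Let $\lambda>\omega$ satisfy $\lambda\ge\omega\ee^{\ell_s(x)}$. By lemma~\ref{lem:operators}, \textit{iii)} and \textit{iv)}, $\partial^N$ acts as $g+O(\theta\lambda^N)$. For large~$m$, the spectral radius of~$\partial$ is therefore at most~$\lambda$, with equality if $|g|=\lambda^N$. We conclude by~(C1).

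\textit{ii)} Let $F$ be the ring of functions on the cover $t^{1/\nu}$ of the circle. Let $M=F\{\partial\}/F\{\partial\}P$ and $\lambda=\omega|a|$. We have $g=\sigma^\nu$, where $\sigma\in F^*$ is a $p^m$-th power whose Galois conjugates are the $\zeta\sigma$ with $\zeta^\nu=1$. Set
\[\xi=\partial^{N/\nu},\qquad B=\xi-\sigma,\qquad Q=\sum_{i<\nu}\sigma^i\xi^{\nu-1-i}.\]
Then $|P-QB|=O(\theta\lambda^N)$. Consider the map $(\alpha,\beta)\mapsto\alpha B+Q\beta$, where $\alpha$ and~$\beta$ have smaller orders than $Q$ and~$B$ respectively. Its commutative analogue is a bijective isometry onto the operators of order less than~$N$, for the norm $\max(|\alpha||B|,|Q||\beta|)$, because $Q\equiv\nu\sigma^{\nu-1}$ modulo~$B$. By lemma~\ref{lem:operators}, so is the map itself, for large~$m$. The contraction principle now gives $P=(Q+\alpha)(B+\beta)$, with $\alpha$ and~$\beta$ of relative size $O(\theta)$.

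Thus $M'=F\{\partial\}/F\{\partial\}(B+\beta)$ and its $\nu$ Galois conjugates are quotients of~$M$. On them, $\xi$ acts as the various $\zeta\sigma$, up to a relative error $O(\theta)$. Hence $(\nu\sigma^{\nu-1})^{-1}Q$ acts as $1+O(\theta)$ on~$M'$, and as $O(\theta)$ on the other conjugates. It follows that $M$ surjects onto the direct sum of the conjugates, and this map is bijective by comparison of ranks. So $\Ps_m(s)$ is the direct image of~$M'$, and we conclude by the projection formula.
\end{proof}

If $g=1$, then $\ell_s$ is constant on~$\Gamma_X$ and $s$ has no zero. If this constant is at most~0, take the trivial connection. Otherwise, for large~$m$, the conductor of~$\Ps_m(s)$ agrees with~$\ell_s$ at one point of~$\Gamma_X$, hence with $\ell_s^+$ everywhere by proposition~\ref{prop:direct}. We now assume that $g\ge2$, and write $n=n_0p^{k}$ with $n_0$ prime to~$p$.

\begin{lemma}\label{lem:tame}
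We may assume that
\begin{equation}\label{eq:star}
\text{every non-zero slope of $\ell_s$ on $\Gamma_X$ lies in $\Z[1/p]$ and outside $[-1,1]$.}
\end{equation}
\end{lemma}
\begin{proof}
Let $\nu>n$ be a multiple of~$n_0$ that is prime to~$p$. Take the maximal abelian \'etale cover of exponent~$\nu$, and repeat this operation once, as in~\cite{Loo}. Galois \'etale covers of order prime to~$p$ split over discs. So the composite has conductor~0, and the preimage of~$\Gamma_X$ is the new analytic skeleton. By lemma~\ref{lem:covers}, the direct image of a solution is a solution.

Such covers correspond to those of a topological surface of genus~$g$, on which the edges of~$\Gamma_X$ become essential simple closed curves (see~\cite{Sai}). A non-separating curve has order~$\nu$ in the homology modulo~$\nu$, and a separating curve lifts to non-separating curves in the first cover. Hence all local degrees along edges are divisible by~$\nu$, and the new slopes lie in~$\frac\nu n\Z$.
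\end{proof}

We assume~\eqref{eq:star} from now on. It also holds for the non-zero constant multiples of~$s$.

\begin{lemma}\label{lem:stable}
Let $a\in X(K)$, and let $I$ be an open segment of the path from $a$ to~$\Gamma_X$ on which $\ell_s>0$. Let $\nu$ be prime to~$p$. There is an $s$-bounded connection on~$X$ that is $\nu$-stable on some circle centred at~$a$ and passing through a point of~$I$.
\end{lemma}
\begin{proof}
Consider the connected component of $\{\ell_s>0\}\cap\Gamma_X$ that the path reaches, and let $V$ be its preimage under the retraction onto~$\Gamma_X$. Each end of~$V$ is an annulus $\{1<|t|<\rho\}$, on whose skeleton $\ell_s=\sigma\log|t|$ with $\sigma>1$. Glue the disc $\{|t|<\rho\}$ to each end. We obtain a projective curve~$X'$.

Let $\Gamma$ be the skeleton of~$X'$ formed by $\Gamma_X\cap V$, the Gauss points of the added discs, and the points with $\ell_s\ge0$ on the paths that lead to~$a$ and to the zeros of~$s$ in~$V$. Extend $\ell_s$ continuously to a rational function~$\varphi$ on~$\Gamma$. It is positive, except at some end-points that bound closed discs. By~\eqref{eq:zeros}, we have $d_\varphi\ge0$ on~$V$. At the Gauss points, $d_\varphi=\sigma-1>0$. In particular, $X'$ has genus at least~2.

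Take a point $z\in I$ of type~2 as a vertex. Apply lemma~\ref{lem:nef},~\textit{i)}, to $\Ls=\Ls_{\nu n,\varphi}$, scaling $\tau$ so that it has zero reduction. For all~$i\geq0$, the bundle $\Ns\otimes\Ls^i$ has a section whose reduction on~$\Cs_z$ vanishes to any prescribed order in $\{1,\dots,\nu\}$ in the direction of~$a$. Its image under~$\tau$ is a form~$s'$ on~$X'$, of weight divisible by~$\nu$, such that $\ell_{s'}<\varphi$ on~$\Gamma$ and $\ell_{s'}(z)=\varphi(z)-O(1/i)$. Take $i$ so large that $\ell_{s'}(z)>0$. Choose the order so that the slope of $\log\|s'\|$ from $z$ towards~$a$ is prime to~$\nu$. By proposition~\ref{prop:approx},~\textit{ii)}, the connection $\Ps=\Ps_m(s')$ is $\nu$-stable on a fixed circle just below~$z$, for large~$m$.

By proposition~\ref{prop:approx},~\textit{i)}, for large~$m$, we have $c_\Ps\le\varphi$ at the vertices where $\varphi>0$. Let $x$ be a vertex with $\varphi(x)=0$. On its edge, choose a point $x'\ne x$ of type~2 with $\ell_{s'}(x')<0$. The conductor at~$x'$ tends to~0. By transfer, $\Ps$ is eventually trivial on a neighbourhood of the closed disc bounded by~$x$. Convexity now gives $c_\Ps\le\varphi$ on~$\Gamma$, and (C4) gives $c_\Ps\le\ell_s^+$ on~$V$. Since $\Ps$ is trivial near the ends of~$V$, we may extend $\Ps_{|V}$ to~$X$ by the trivial connection.
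\end{proof}

\subsection{Covers with a prescribed local extension}

We call a cover of a projective curve \emph{$s$-admissible} if it is $s$-bounded and each of its branch points lies in an open disc on which $\ell_s$ takes a positive value. This property passes to Galois closures. Over~$X$, it is also stable under composition, by lemma~\ref{lem:covers} and because the image of an open disc in~$X$ is contained in an open disc (see \cite[section~4.5]{Ber90}).

In this section, $\eta$ is a sufficiently small positive element of $\log|K^*|$. We will use the following case of Hensel's lemma several times: if $|w_0^p-w_0-f|<1$ and $|pw_0^p|<1$, then the equation $w^p-w=f$ has a solution.

\begin{lemma}\label{lem:polynomial}
There are an integer $d$ prime to~$p$ and an integer~$C$, depending only on~$p$, such that for every small~$\eta$ there is a Galois cover $B\to\P^1$ with the following properties:
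\begin{enumerate}[\it i)]
\item after any extension of scalars, it splits over every open disc of radius at most $\ee^{-C\eta}$ that contains no branch point;
\item over $\{|t|>\ee^{C\eta}\}$, it is a disjoint union of copies of the cover $t^{1/d}$;
\item the equation $w^p-w=t$ has a solution in $\Hs(b)$ for every point $b$ over $\{|t|\le\ee^\eta\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $|\gamma|=\ee^{2\eta}$. Define a polynomial $\beta$ and integers $(q,d,i)$ by
\[\begin{array}{lll}
\beta=z^{p+1}+\gamma z^p+z^2,&(q,d,i)=(p,p+1,2)&\text{if }p\ne2,\\[2pt]
\beta=\int_0^z(z^4+2\gamma z^2+z)^2\,\mathrm{d}z,\quad&(q,d,i)=(4,9,3)&\text{if }p=2.
\end{array}\]
In both cases, $\beta-\gamma z^q$ is integral of degree~$d$, with unit leading coefficient. Moreover $\beta'=H^{i-1}$, where $H$ is integral, with unit leading coefficient and separable reduction.

On $\{|z|>|\gamma|\}$, the map $\beta$ is the $d$-th power of a coordinate. If $z_0$ is a root of~$H$, then $\beta-\beta(z_0)$ is the $i$-th power of a coordinate on $\{|z-z_0|<|\gamma|^{-1}\}$. At every other point, $|\beta'|\ge|\gamma|^{-2}$ and the Taylor coefficients are bounded by~$|\gamma|^d$, so that $\beta$ has a local inverse on a disc of radius $|\gamma|^{-d-4}$. Since $d$ and~$i$ are prime to~$p$, the map $\beta$ splits over any disc of at most this radius that contains no critical value.

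Choose $z_1\in K^\circ$ with $|\beta'(z_1)|=1$, and $\rho$ with $\gamma\rho^{q-1}=-\beta'(z_1)$. Set
\[t=\frac{\beta(z_1+\rho u)-\beta(z_1)}{\gamma\rho^q}=u^q-u+\sum_{j\ge2}b_ju^j,\qquad|b_j|\le|\rho|^{j-1}.\]
Let $B$ be the Galois closure of $u\mapsto t$. Properties \textit{i)} and \textit{ii)} hold with $C=2d+8$. On the disc $\{|u|<|\rho|^{-1/2}\}$, the last sum has absolute value less than~1, and the image of this disc contains $\{|t|\le\ee^\eta\}$. Hensel's lemma gives \textit{iii)}, with $w_0=u$ if $p\ne2$ and $w_0=u^2+u$ if $p=2$.
\end{proof}

\begin{lemma}\label{lem:bump}
Let $Y$ be a projective curve with a form~$s$. Let $y$ be a point of type~2 with $\ell_s(y)>2C\eta$, and let $f\in\Hs(y)$ satisfy $|f|<\ee^\eta$. There are an $s$-admissible cover $Y'\to Y$, of conductor at most $2C\eta$ at~$y$, and a point $y'$ over~$y$ such that $w^p-w=f$ has a solution in~$\Hs(y')$.
\end{lemma}
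\begin{proof}
We may assume that $f$ is a rational function. Choose a finite non-empty set of branches out of~$y$ such that all the others are open discs containing no pole of~$f$ and no zero of~$s$. Choose a rational function~$g_0$, of absolute value~1 at~$y$ and without poles in these discs, whose reduction has a pole at each chosen branch. On each chosen branch, take a short annulus on which $s$ and~$g_0$ are invertible and $|f|<\ee^\eta$, and on whose skeleton $\ell_s>2C\eta$. Let $W$ be the union of~$y$, the discs and the annuli.

Set $g=ag_0^j$, with $|a|^{dp}=\ee^\eta$ and $j$ large, and set $f_1=f+g^{dp}-g^d$. On the annuli, $f_1\approx g^{dp}$ is a $d$-th power. Near their outer ends, $|f_1|>\ee^{C\eta}$. The normalised pull-back of~$B$ by $f_1\colon W\to\P^1$ is therefore split near these ends, and we extend it to~$Y$ by the split cover. Its branch points lie in~$W$, so they satisfy the required condition. Over~$y$, the equation $w^p-w=f_1$ has a solution~$w$. Hensel's lemma, applied to $w_0=w-g^d$, gives a solution for~$f$.

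Let $x\in W$ be of type~2 or~3. Let $x_0$ be its retraction to the skeleton of~$W$, at distance~$b$ from~$x$. If $|f_1(x_0)|>\ee^{C\eta}$, the cover is split near~$x$. Otherwise, $D_x$ is a disc of radius~$\ee^{-b}$ inside an open unit disc on which $|f_1|\le\ee^{C\eta}$. By the Schwarz lemma, $f_1$ maps the disc of radius $\min(\ee^{-b},\ee^{-2C\eta})$ onto a disc of radius at most~$\ee^{-C\eta}$. This image contains no $K$-rational point, hence no branch point. The conductor at~$x$ is thus at most $(2C\eta-b)^+\le\ell_s(x)^+$.
\end{proof}

\begin{proposition}\label{prop:cover}
Let $x$ be a point of type~2 on the skeleton of an open annulus in~$X$, with coordinate~$t$. Let $E$ be a finite Galois extension of~$\Hs(x)$ whose degree over a subfield $\Hs(x)(t^{1/\nu})$, with $\nu$ prime to~$p$, is a power of~$p$. If $c_E<\ell_s(x)$, there is an $s$-admissible Galois cover of~$X$ such that $E$ embeds in $\Hs(y)$ for every $y$ over~$x$.
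\end{proposition}
\begin{proof}
We build a tower of $s$-admissible covers, following one point~$y$ over~$x$, and take the Galois closure at the end. Let $E_y$ be the compositum of $E$ and~$\Hs(y)$, viewed as an extension of~$\Hs(y)$. Set $\kappa=\ell_s(x)-c_E$.

Shrink the annulus so that $\ell_s>0$ on its skeleton. Choose $a$ and~$b$ in it with $|a|<|t(x)|<|b|$. The cover $z^\nu=(t-a)/(1-t/b)$ is split near both ends, so it extends to an $s$-admissible cover of~$X$ of conductor~0. After this step, $E_y$ is Galois of some degree~$p^j$, and
\begin{equation}\label{eq:invariant}
0\le c_{E_y}\le\ell_s(y)-\kappa.
\end{equation}

Let $\eta'=2C\eta$, with $\eta$ so small that lemma~\ref{lem:bump} applies to~$\eta'$, that $\omega\ee^{\eta'}<1$ and that $2Cj\eta'<\kappa$. As long as $\ell_s(y)-\kappa\ge\eta'$, apply lemma~\ref{lem:bump} to a parameter~$f$ with $|f|=\ee^{\eta/2}$. We have $\|\mathrm{d}f\|_{y'}=\|\mathrm{d}w\|_{y'}\le\ee^{\eta/2p}$, so that $\delta(y')\ge\eta/4$. By lemma~\ref{lem:covers},~\textit{i)}, inequality~\eqref{eq:invariant} is preserved. After finitely many steps, we reach $c_{E_y}<\eta'$, with $\ell_s(y)\ge\kappa$.

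If $E_y$ is not trivial, it contains a cyclic extension $\Hs(y)(u^{1/p})$ of degree~$p$, with $|u|=1$ and conductor less than~$\eta'$. We put it in the classical normal form. The element $u$ is not a parameter, for the conductor would then be $-p\log\omega$. So its reduction is a $p$-th power. Since $\Hs(y)$ is stable (see \cite[th\'eor\`eme~4.3.14]{Duc}), it contains an element closest to~$u^{1/p}$. After dividing by it, we may assume that this element is~1. Write $u=1+\pi^pf$. Then either $|f|\le1$, or $f$ is a parameter and the conductor is $\log|f|$. In both cases, $|f|<\ee^{\eta'}$.

If $w^p-w=f$, then $|(1+\pi w)^p-u|<\omega^p$, so that $u$ is a $p$-th power. Hence lemma~\ref{lem:bump}, applied with~$\eta'$ and~$f$, lowers the degree of~$E_y$. It does not increase $c_{E_y}$, and it lowers $\ell_s(y)$ by at most~$2C\eta'$. By the choice of~$\eta$, we may repeat this step $j$ times.
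\end{proof}

\subsection{Proof of the converse}

Let $\Es(f)$ be the connection of rank~1 with solution $\exp(\pi f)$. It is trivial where $|f|<1$. In particular, it has finite order near any point, and is trivialised there by a Kummer cover.

Let $x$ be a point with $\ell_s(x)>0$. Let $h$ be a coordinate on~$D_x$, centred at~$\tilde x$ and scaled so that $s=\mathrm{d}h^n$ at~$\tilde x$. The closed disc $D_x^+=\{|h|\le1\}$ has radius $\ee^{-\ell_s(x)}$ in~$D_x$. On it, $h$ is well defined up to an $n_0$-th root of unity and a term of absolute value less than~1.

\begin{definition}
A connection is \emph{of type~$s$} at~$x$ if it is trivialised by a finite \'etale cover of a neighbourhood of~$x$, and its restriction to~$D_x^+$ is a sum of copies of $\bigoplus_{\zeta^{n_0}=1}\Es(\zeta h)$.
\end{definition}

Such a connection has conductor $\ell_s(x)$. Here is our source of examples. Let $\psi$ be a cover with $c_\psi(x)<\ell_s(x)$, and let $f$ be a function that satisfies
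\begin{equation}\label{eq:model}
(\mathrm{d}f)^n\approx s\quad\text{and}\quad|f|<\|\mathrm{d}f\|^2
\end{equation}
at every point~$y$ over~$x$. Then $\psi_*\bigoplus_\zeta\Es(\zeta f)$ is of type~$s$ at~$x$. Indeed, $\psi$ splits over a disc larger than~$D_x^+$, and the sheet over~$D_x^+$ through~$\tilde y$ is the closed disc of radius $\|\mathrm{d}f\|_y^{-1}$ in~$D_y$. On it, the non-linear terms of $f$ and~$h$ have absolute value less than~1. So $|f-f(\tilde y)-\zeta h|<1$ for some~$\zeta$.

\begin{proposition}\label{prop:absorb}
Let $\Gs_1$ and $\Gs_2$ be connections of the same rank on an open annulus in~$X$, both of type~$s$ along its skeleton. There are $\kappa>0$ and a connection~$\As$ on~$X$, with $c_\As\le(\ell_s-\kappa)^+$, such that $\Gs_1\otimes\As\simeq\Gs_2\otimes\As$ on a sub-annulus.
\end{proposition}
\begin{proof}
After shrinking, both connections are trivialised by a Galois \'etale cover~$Y$ that is itself an annulus. They correspond to representations of its group~$G$. Let $x$ be a point of type~2 on the skeleton and let $y$ be its preimage. The component~$\Delta$ of the preimage of~$D_x^+$ that contains~$\tilde y$ is a closed disc of some radius $\rho<1$ in~$D_y$. Its stabiliser is
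\[G'=\{\gamma\in G\ :\ |\gamma f-f|\le\rho\,|f|\text{ for all }f\in\Hs(y)\},\]
which is a normal subgroup. The Galois cover $Y/G'$ has a section over~$D_x^+$. So it splits there, and over a slightly larger disc. Hence $E=\Hs(y)^{G'}$ satisfies $c_E<\ell_s(x)$. Since $\Gs_1$ and~$\Gs_2$ are isomorphic on $D_x^+=\Delta/G'$, their representations are isomorphic on~$G'$, and the two connections become isomorphic on~$Y/G'$.

Choose $\kappa\in\log|K^*|$ with $0<2\kappa<\ell_s(x)-c_E$. For $i=1,2$, let $s_i$ be a constant multiple of~$s$ with $\ell_{s_i}=\ell_s-i\kappa$. A cover of annuli is residually a power map, so $E$ has the form required in proposition~\ref{prop:cover}. We obtain an $s_2$-admissible Galois cover $\psi\colon T\to X$. Set $\Ts=\psi_*\Os_T$. By the projection formula, $\Gs_1\otimes\Ts\simeq\Gs_2\otimes\Ts$ near~$x$.

It remains to remove the singularities of~$\Ts$. Let $a$ be a branch point. Along the path from~$\Gamma_X$ to~$a$, the function $\ell_s$ decreases from a value greater than~$2\kappa$ to~$-\infty$. On the segment where $\kappa<\ell_s<2\kappa$, we have $c_\psi=0$. Over the annulus of some sub-segment, $\psi$ is therefore a disjoint union of Kummer covers of degree~$\nu$ prime to~$p$. Lemma~\ref{lem:stable} provides an $s_1$-bounded connection~$\Ps_a$ on~$X$ that is $\nu$-stable on a circle~$C_a$ of this annulus. Set $\Ps=\bigotimes_a\Ps_a$. Then
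\[\Ts\otimes\Ps\simeq\Ps^{\oplus\deg\psi}\quad\text{on each }C_a.\]
Let $D_a$ be the closed disc bounded by~$C_a$. The maximal ones among these discs are disjoint and contain all the branch points. They do not contain~$x$, since $\ell_s<2\kappa$ on them. Glue $\Ps^{\oplus\deg\psi}$ on these discs to $\Ts\otimes\Ps$ outside, along the circles. The resulting connection~$\As$ is $s_1$-bounded and agrees with $\Ts\otimes\Ps$ near~$x$. Finally, every neighbourhood of~$x$ contains a sub-annulus.
\end{proof}

Let $\Gamma$ be the union of~$\Gamma_X$ and of the points with $\ell_s\ge0$ on the paths from~$\Gamma_X$ to the zeros of~$s$.

\begin{lemma}\label{lem:local}
Let $x\in\Gamma$. There is a connection $\Gs_x$ near~$x$, of conductor $\ell_s(x)^+$ at~$x$, with the following property. On each branch out of~$x$, close enough to~$x$, it is of type~$s$ if $\ell_s>0$ there, and trivial otherwise.
\end{lemma}
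\begin{proof}
\emph{First case: $\ell_s(x)>0$.} After a Kummer cover, which has conductor~0, we may write $s=(g\,\mathrm{d}t^{p^k})^{n_0}$, where $t$ is a parameter. Let $q=p^{k+1}$, and consider the cover $z^q-az=t$, where $\rho=|az/t|$ is less than~1 and close to~1. By Hensel's lemma, its conductor is at most $-2\log\rho$, which we take less than~$\ell_s(x)$. On it, $z$ is a parameter and $\mathrm{d}t\approx-a\,\mathrm{d}z$. Moreover $g\approx w^q$ for some~$w$: in type~2, the residual extension is obtained by extracting all $q$-th roots, and in type~3, $g$ is approximately a monomial. The function $f=-aw^pz$ satisfies $\mathrm{d}f\approx w^p\,\mathrm{d}t$ and $|f|=\|\mathrm{d}f\|>1$. Hence \eqref{eq:model} holds. These strict inequalities, and the one for the conductor, persist along each branch near~$x$.

\emph{Second case: $\ell_s(x)=0$, and the set $\Sigma$ of branches on which $\ell_s$ has positive slope is not empty.} Then $x$ has type~2. The slopes $\sigma$ along~$\Sigma$ exceed~1, by \eqref{eq:star} if $x\in\Gamma_X$, and by \eqref{eq:zeros} otherwise. We pass to a tower of covers of the germ at~$x$, keeping the notation $x$, $\Sigma$, $\sigma$ at each stage. Each cover will be residually separable and residually \'etale outside~$\Sigma$, with conductor less than~$\ell_s$ along~$\Sigma$. By lemma~\ref{lem:covers}, the composite~$\psi$ has the same properties.

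If $x\notin\Gamma_X$, it is the Gauss point of a disc with coordinate~$t$, and $\Sigma=\{\infty\}$. Take the Galois closure of S.~Abhyankar's cover $z^q+1/z=t$ (see~\cite{Abh}). Here $q$ is a large power of~$p$, congruent to~1 modulo~$n_0$, and modulo~$2n_0$ if $p$ is odd. The reduction is \'etale over the affine line. Expanding around a root with $|z|^q=|t|$ shows that the conductor is $\frac{q+1}{q-1}\log|t|$ for $|t|$ slightly greater than~1. In the reduction, two distinct roots with a pole over~$\infty$ satisfy $(z_1-z_2)^{q-1}=1/(z_1z_2)$. The ramification index~$e$ over~$\infty$ therefore satisfies $q-1\mid2e$, so it is large and divisible by~$n_0$. The new slopes are congruent to $e\sigma$ modulo~$\Z$, and are at least $e\big(\sigma-\frac{q+1}{q-1}\big)$ by lemma~\ref{lem:covers}. Thus we may always assume that the slopes along~$\Sigma$ lie in $\Z[1/p]$ and exceed~1.

Choose a uniformiser~$u$ at each point of $\Sigma\subset\Cs_x$, and write $\wp(g)=g^p-g$. Any family of Laurent series in these uniformisers is, modulo the image of~$\wp$, the family of expansions of a function on $\Cs_x\setminus\Sigma$. This holds because $\wp$ is surjective on $H^1(\Cs_x,\Os)$ and on power series (compare~\cite{Katz}). Apply this to the family~$(1/u)$, lift the resulting function to a function~$g$, and take the cover $w^p-w=g$. Along~$\Sigma$, near~$x$, it is isomorphic to $w^p-w=1/u$, by Hensel's lemma. So its conductor has slope at most~1. By the Riemann--Hurwitz formula, it replaces $\sigma$ by $1+p(\sigma-1)$. After several such steps, all the slopes along~$\Sigma$ are integers prime to~$p$.

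On each branch of~$\Sigma$, we now have $s\approx(\mathrm{d}f)^n$ for a monomial $f=\alpha u^{-\sigma}$ with $|\alpha|=1$. It satisfies~\eqref{eq:model}. For each $n_0$-th root of unity~$\zeta$, lift to a function~$f_\zeta$ a function on $\Cs_x\setminus\Sigma$ that is congruent to $\zeta f$, modulo the image of~$\wp$, at every point of~$\Sigma$. Dwork's series $\exp(\pi(z^p-z))$ converges beyond the unit disc. Hence $\Es(f_\zeta)\simeq\Es(\zeta f)$ along~$\Sigma$, near~$x$. On the other branches, $\psi$ splits and $\Es(f_\zeta)$ is trivial. We take $\Gs_x=\psi_*\bigoplus_\zeta\Es(f_\zeta)$, whose conductor at~$x$ is~0.

In all other cases, we take the trivial connection.
\end{proof}

\begin{proposition}\label{prop:converse}
There is a connection $\Fs$ on~$X$ such that $c_\Fs=\ell_s^+$.
\end{proposition}
\begin{proof}
By compactness, the domains of finitely many~$\Gs_x$ cover~$\Gamma$. They contain all but finitely many components~$D$ of $X\setminus\Gamma$, and we add the missing ones as further charts. If $\ell_s\le0$ at the boundary of~$D$, we use the trivial connection on it. Otherwise, $s$ has no zero in~$D$, so $s\approx\mathrm{d}f^n$ for a constant multiple~$f$ of a coordinate. We then use $\bigoplus_\zeta\Es(\zeta f)$, which is of type~$s$ near the boundary.

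After shrinking, the charts meet only in pairs, along finitely many disjoint annuli. On each of these annuli, the two connections are both trivial or both of type~$s$. Taking direct sums of copies, we may assume that all the ranks are equal. Apply proposition~\ref{prop:absorb} on each annulus of the second kind, and let $\As$ be the tensor product of the resulting connections. Shrink the charts so that they meet along the sub-annuli it provides. The local connections, tensored with~$\As$, now glue to a connection~$\Fs$ on~$X$. At each point, $c_\As$ is either zero or less than~$\ell_s$. By (C2), we have $c_\Fs=\ell_s^+$ on~$\Gamma$.

Let $D$ be a component of $X\setminus\Gamma$, with boundary~$x$. By (C4), we have $c_\Fs\le\ell_s^+$ on~$D$, and both sides vanish if $\ell_s(x)\le0$. Assume that $\ell_s(x)>0$. By proposition~\ref{prop:direct}, there is a form~$s'$ with $\ell_{s'}\le c_\Fs$ everywhere and with equality at~$x$. By~\eqref{eq:zeros}, we have $0\le d_{\ell_{s'}}(x)\le d_{\ell_s}(x)=0$. So $s'$ has no zero in~$D$, and $c_\Fs\ge\ell_{s'}=\ell_s$ on~$D$.
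\end{proof}

This proves theorem~\ref{thm:main} when $p>0$.

\begin{proof}[Proof of corollary~\ref{cor:Cp}]
Here $X$ may be affinoid or projective. Set $\varphi=-\log\Rc-A$. Conditions \textit{i)} and \textit{ii)} say that $\varphi$ is rational on a skeleton, that it decreases with slope~1 outside it, and that $d_\varphi\ge0$. We saw in the proof of proposition~\ref{prop:direct} that they are necessary, and \textit{iii)} clearly is.

Conversely, on a projective curve over~$\overline{\mathbf{F}}_p$, a line bundle of degree~0 on every component is torsion. Lemma~\ref{lem:nef} thus gives two forms with $\varphi=\max(\ell_{s_1},\ell_{s_2})$. (If $X$ is projective of genus~1, then $\Rc$ is constant and we take an invariant form.) Let $a\in X(K)$. Along the path from $a$ to~$\Gamma_X$, the function $\varphi$ is increasing, and by \textit{iii)} it vanishes at radius~$\Rc(a)$. Hence $\Rc=\min_j\Rc_S(\cdot,s_j)$ on~$X(K)$, and everywhere by continuity. We conclude by theorem~\ref{thm:main}.
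\end{proof}

\subsection{Residue characteristic zero}\label{sec:zero}

Assume that $p=0$. Let $t$ be a non-constant meromorphic function on~$X$. At any point of type~2, some translate of~$t$ is a parameter. By (C1) and the Christol--Dwork theorem (see \cite[theorem~6.5.3]{KedBook}), the conductor of the connection defined by an operator $\partial^r+\sum_ja_j\partial^{r-j}$ is therefore
\begin{equation}\label{eq:CD}
c=\max_j\ell_{\gamma_j}^+,\quad\text{where }\gamma_j=a_j\,\mathrm{d}t^j.
\end{equation}
The converse implication follows at once. By lemma~\ref{lem:projective}, we may assume that $X$ is projective. If $P_0$ is the operator of lemma~\ref{lem:oper} with $N=n$, then $P_0-s$ has conductor~$\ell_s^+$.

For the direct implication, a meromorphic cyclic vector of~$\Fs$ gives~\eqref{eq:CD}, and we have to remove the poles of the~$\gamma_j$. Let $\Gamma$ be the union of~$\Gamma_X$ and of the paths towards the zeros and poles of the non-zero~$\gamma_j$, each stopped at the first point where $c=0$. By~\eqref{eq:CD}, $c$ is rational on~$\Gamma$. Where $c>0$, we have $d_c\ge0$ by \eqref{eq:zeros} and~\eqref{eq:CD}. Where $c=0$, this holds too, since the slope of~$c$ at an end-point outside~$\Gamma_X$ is at least~1. If $X$ is projective of genus~1, all the $d_c(x)$ vanish. Then $c+A$ is harmonic on~$\Gamma$, hence constant, and an invariant form answers the question. We exclude this case.

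Fix~$j$. On each edge where $(j-1)c$ has a non-integral slope, insert a vertex, and replace this function by the convex function with the same end values whose slopes are the two nearest integers. Call the result~$j\varphi$, and set $\Ls=\Ls_{j,\varphi}$.

The bundle $\Ks\otimes\Ls^{-1}$ has degree~$-1$ on the inserted components. On an old component that meets $i\ge1$ inserted ones, its degree is less than~$i$. On the remaining components, its degree is at most~0. Unless $j=1$ and $X$ is projective, its degree is negative on some component. By connectedness, it then has no non-zero section on the special fibre, so that $H^1(\Xk,\Ls)=0$.

The poles of~$\gamma_j$ lie in discs at whose boundaries $c=0$ and $\|\gamma_j\|\le1$. Its polar parts are thus integral for~$\Ls$. We deduce that there is a meromorphic form~$\gamma_j'$ on~$X$ with the same polar parts and with $\log\|\gamma_j'\|\le(j-1)c$ on~$\Gamma$. This also holds when $j=1$ and $X$ is projective: the obstruction in $H^1(\Xk,\Ks)=K^\circ$ is then the sum of the residues of~$\gamma_1$, which is zero.

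The form $s_j=\gamma_j-\gamma'_j$ is regular on~$X$. At a point of~$\Gamma$ where $c=0$, we have $\ell_{s_j}\le0$. At a point where $c>0$, we have $\ell_{\gamma'_j}<c$, hence $\max_j\ell_{s_j}=\max_j\ell_{\gamma_j}$. By (C4), both relations extend to the discs attached to these points. Therefore $c=\max_{1\le j\le r}\ell_{s_j}^+$, which completes the proof of theorem~\ref{thm:main}.

\end{document}
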